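# The Two-Bidder All-Pay Auction with an Arbitrary Joint Distribution of Types

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ding (2026) solves the two-bidder all-pay auction with independent private values and leaves dependence open. This paper characterizes all equilibria for every joint distribution of private values. Types may be multidimensional, values may be unbounded, and the prior may be singular. Pure common values are covered as well. Both bidders bid the same convex function of a cost-weighted rank. This function is an explicit integral and is the same in all equilibria. The ranks are exactly the saddle points of a zero-sum game in which no bids are made. If one bidder satisfies the usual monotonicity condition, that game is an optimal transport problem. If both do, the equilibrium is unique and has a closed form that contains Ding's. Without monotonicity, uniqueness can fail, but it holds for generic finite models and after adding arbitrarily small private noise. For general interdependent values, monotonicity gives a unique allocation without any continuity assumption.

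## 1 Introduction

Rivals in a contest usually know something about each other. The two-bidder all-pay auction, however, has been solved explicitly for arbitrary distributions only when values are private and independent. Theorem 1 of Ding (2026) gives the unique equilibrium in that case, for bounded values with no atom at zero. Ding's conclusion asks whether the approach extends to correlated or interdependent values. This paper answers that question.

The main result (Theorem 1) removes independence and puts no other restriction in its place. Line up a bidder's types from the highest bid to the lowest. Give each type a length equal to its probability times its marginal cost $1/v$, and call its position in the line its *rank*. Whatever the joint distribution, the two bidders use the same convex map from ranks to bids, and this map is common to all equilibria. What remains is to decide which type holds which rank. That is a zero-sum game defined directly from the primitives, and its saddle points give precisely the equilibria of the auction.

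The main difficulty is that correlation destroys monotonicity. Higher values need not bid more, and different types face different bid distributions, so the usual differential equation is unavailable. The proof instead compares deviations *across* the two bidders. Relabeling one bidder's bids has the same effect on the allocation as applying the inverse relabeling to the other's. This yields Ding's matching equation in full generality. Comparing an upward deviation of one bidder with a downward deviation of the other yields convexity.

The remaining results solve the ranking game or show that its solution is unique.

- Theorem 2 gives a closed form and uniqueness when both bidders are ordered in the sense of Siegel (2014), with arbitrary marginals. If only one is ordered, the equilibrium solves a transport problem and may be non-monotone. It is still unique under strict affiliation and mild continuity conditions.
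- Theorem 3 gives uniqueness with no order on types. Example 2 shows that some condition is needed, even for affiliated private values.
- Theorem 4 treats general interdependent values with ordered bidders. Example 3 shows that the uniqueness conclusions of Theorem 1 fail for general interdependent values.

Earlier work on dependent types takes one of two routes. The first studies monotone equilibria. Following Amann and Leininger (1996) on independent values, Krishna and Morgan (1997) treat symmetric affiliated signals, Siegel (2014) treats finitely many types, and Lu and Parreiras (2017) treat continuous primitives. The second allows non-monotone equilibria in symmetric models with finitely many types (Rentschler and Turocy, 2016; Chi, Murto and Välimäki, 2019). Olszewski and Siegel (2023) and Haimanko (2023) prove general existence theorems in the tradition of Milgrom and Weber (1985), where the prior is absolutely continuous with respect to the product of its marginals. Theorem 1 needs no monotonicity, symmetry, finiteness or absolute continuity.

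Several ingredients are borrowed. The cost weights are those of Zheng (2019) and Ding (2026). The auction is strategically zero-sum in the sense of Moulin and Vial (1978), a property of two-bidder all-pay auctions used by Pavlov (2023). That zero-sum Bayesian games need no absolute continuity goes back to Mamer and Schilling (1986). Einy, Haimanko, Orzach and Sela (2017) found equal bid distributions in a class of monotone common-value equilibria. To my knowledge, the general matching identity, the convexity and the equivalence with the ranking game are new.

Section 2 derives the equilibrium. Section 3 discusses uniqueness and comparative statics, Section 4 treats general interdependent values, and Section 5 concludes. Proofs are in the Appendix.

## 2 The Explicit Equilibrium

Bidder $i\in\{1,2\}$ observes a type $s_i$ in a standard Borel space $\Theta_i$. The prior $\pi$ on $\Theta_1\times\Theta_2$ is arbitrary, with marginals $\pi_i$. Bidder $i$ values the prize at $v_i(s_1,s_2)>0$. Both bidders pay their nonnegative bids, the higher bid wins, and ties are broken uniformly. A strategy is a measurable map from types to bid distributions. In an equilibrium, almost every type uses only best replies. Strategies that agree for almost every type are identified.

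Until Section 4, assume that
$$
v_i(s_1,s_2)=\frac{w(s_1,s_2)}{c_i(s_i)},\qquad w>0,\quad c_i>0,\quad \mathbb E[w]<\infty. \tag{1}
$$
**Every private-value model satisfies (1)**, with $w=1$ and $c_i=1/v_i$. So does every pure common-value model with finite mean, with $c_i=1$.

For an event $E$ determined by types and the bidders' independent randomizations, write
$$
\kappa(E)=\mathbb E[w\mathbf 1_E],\qquad \mu_i(E)=\mathbb E[c_i\mathbf 1_E],\qquad m_i=\mathbb E[c_i]\in(0,\infty].
$$

A *ranking* for bidder $i$ assigns to each type a possibly random rank $\sigma_i\in(0,\infty]$ such that
$$
\mu_i\{\sigma_i\le r\}=\min\{r,m_i\}\qquad\text{for all }0<r<\infty. \tag{2}
$$
In the *ranking game* each bidder chooses a ranking, and the smaller rank wins. Bidder 1 maximizes, and bidder 2 minimizes,
$$
R(\sigma_1,\sigma_2)=\kappa\{\sigma_1<\sigma_2\}+\tfrac12\kappa\{\sigma_1=\sigma_2\}.
$$

**Theorem 1.** *Let $\pi$ be any prior, and assume (1).*

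*(i) The ranking game has a saddle point. At every saddle point, the limit*
$$
k(r)=\lim_{\varepsilon\downarrow0}\frac{\kappa\{\sigma_1,\sigma_2\in(r,r+\varepsilon)\}}{\varepsilon^2} \tag{3}
$$
*exists for all $r>0$. It is nonincreasing in $r$ and does not depend on the saddle point.*

*(ii) The equilibria of the auction are exactly the profiles*
$$
b_i=\beta(\sigma_i),\qquad \beta(r)=\int_r^\infty k(u)\,du, \tag{4}
$$
*where $(\sigma_1,\sigma_2)$ is a saddle point.*

*(iii) Consequently an equilibrium exists, and equilibria are interchangeable and form a convex set. There is one convex function $H$ such that, in every equilibrium,*
$$
\mathbb E\big[c_1\mathbf 1\{b_1>b\}\big]=\mathbb E\big[c_2\mathbf 1\{b_2>b\}\big]=H(b)\qquad\text{for all }b>0. \tag{5}
$$
*In every equilibrium, $\mathbb E[c_ib_i]=\int_0^\infty\beta$, and $\kappa\{\text{1 wins}\}$ equals the value of the ranking game.*

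**Remark 1.** With private values, all equilibria therefore have the same winning probabilities and the same expected costs $\mathbb E[b_i/v_i]$. With common values, both bidders have the same bid distribution, whatever their information. It has a nonincreasing density on $(0,\infty)$, and revenue is $2\int_0^\infty\beta$ in every equilibrium.

The idea behind (3) is short. Take a band of ranks of width $\varepsilon$, and consider the event that both bidders are in the band and bidder 2 wins. Bidder 1 can capture this event by moving all his bids in the band to its top. Bidder 2 gives up at most this event by moving all her bids in the band to its bottom. Neither move is profitable, so the weight of the event lies between bidder 2's saving and bidder 1's extra cost. Both are about $|\beta'|\varepsilon^2/2$, which gives (3). That the saving never exceeds the extra cost forces $\beta$ to be convex.

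We now solve the ranking game when types are ordered. Suppose that $\pi$ has a density $f>0$ with respect to $\pi_1\otimes\pi_2$, and put
$$
K=\frac{wf}{c_1c_2}.
$$
Call bidder $i$ *ordered* if $\Theta_i\subseteq\mathbb R$ and $v_if$ is strictly increasing in $s_i$ for every $s_j$. This is the monotonicity condition of Krishna and Morgan (1997) and Siegel (2014). Equivalently, $K$ is strictly increasing in $s_i$. The marginals may have atoms, gaps and singular parts.

For real types, let $Q_i:(0,1)\to\Theta_i$ be the quantile function of $s_i$. Write $s_i=Q_i(p_i)$ with $p_i$ uniform, using independent randomization within atoms. Define
$$
S_i(p)=\int_p^1c_i(Q_i(u))\,du,\qquad \theta_i=Q_i\circ S_i^{-1}.
$$
The *sorted ranking* is $\sigma_i=S_i(p_i)$, and $\theta_i(r)$ is the type that holds rank $r$ in it.

**Theorem 2.** *Assume (1), and let bidder 2 be ordered.*

*(i) Bidder 2 bids $\beta(S_2(p_2))$ in every equilibrium. Bidder 1's equilibrium strategies are exactly $\beta(\sigma_1)$, where the ranking $\sigma_1$ solves the transport problem*
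$$
\max_{\sigma_1}\ \mathbb E\big[c_1\,\Gamma(s_1,\sigma_1)\big],\qquad \Gamma(s_1,r)=\int_{\min\{r,m_2\}}^{m_2}K(s_1,\theta_2(u))\,du. \tag{6}
$$

*(ii) If bidder 1 is also ordered, the equilibrium is unique. With $m=\min\{m_1,m_2\}$, it is*
$$
b_i(p)=\int_{\min\{S_i(p),m\}}^{m}K(\theta_1(r),\theta_2(r))\,dr. \tag{7}
$$

*(iii) The equilibrium is also unique if $\pi_2$ is atomless, $K$ is continuous in $s_2$, and $K(s_1,\cdot)/K(s_1',\cdot)$ is strictly monotone whenever $s_1\ne s_1'$. For private values, the last condition holds under strict affiliation.*

Suppose that types are private values. Label the bidders so that $m_1\ge m_2$. Put $\alpha=S_1^{-1}(m_2)$, and let $\phi=S_2^{-1}\circ S_1$ on $(\alpha,1)$. If $\hat f(p,q)=f(Q_1(p),Q_2(q))$ denotes the copula density, then (7) says that $b_1=0$ on $[0,\alpha]$ and otherwise
$$
b_1(p)=\int_\alpha^pQ_2(\phi(u))\,\hat f(u,\phi(u))\,du,\qquad
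b_2(q)=\int_0^qQ_1(\phi^{-1}(u))\,\hat f(\phi^{-1}(u),u)\,du .
$$
Under independence, $\hat f=1$ and both bidders are ordered. This is Ding's Theorem 1, now also for unbounded values.

The copula changes the bids but not the matching $\phi$. For smooth densities this can be read from the differential equation of Lu and Parreiras (2017). It holds much more generally.

**Corollary 1.** *Let types be private values with any joint distribution. A monotone equilibrium exists if and only if the sorted rankings form a saddle point, and there is at most one. In it, bidder 1 wins almost surely when $S_1(p_1)<S_2(p_2)$ and loses almost surely otherwise.*

*Proof.* By (5), a monotone equilibrium strategy must be $\beta(S_i(p_i))$. The proof of Theorem 1 shows that any rankings representing an equilibrium form a saddle point, and that ties have probability zero. The converse is Theorem 1(ii). ∎

The transport problem also gives closed forms for non-monotone equilibria.

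**Example 1.** Bidder 2 has value $q$. Bidder 1 has value $1$ and sees a signal $p$ about $q$. Their joint density on $(0,1)^2$ is $f=1+\rho(2p-1)(2q-1)$, where $0<\rho<1/3$. Bidder 2 is ordered, $S_2(q)=-\ln q$ and $m_1=1$. Bidder 1's ranks therefore correspond to $q\in(1/e,1)$, and
$$
\Gamma(p,-\ln q)=q-\rho(2p-1)\,q(1-q).
$$
Problem (6) matches higher signals with lower values of $q(1-q)$. The signal matched with $q$ is
$$
p(q)=\begin{cases}\big|\ln\frac q{1-q}\big|,& 1/e<q\le1-1/e,\\[2pt] 1+\ln q,&1-1/e<q<1.\end{cases}
$$
By (3) and (4), $b_2(q)=\int_{1/e}^qf(p(u),u)\,du$ for $q>1/e$, and lower values bid zero. A signal $p<\ln(e-1)$ randomizes between the bids of the two values $q=1/(1+e^{\pm p})$, choosing each with probability $1-q$. In this range, a higher signal moves one bid up and the other down. By Theorem 2(iii), this is the only equilibrium.

## 3 Uniqueness and Comparative Statics

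### 3.1 Uniqueness without Monotonicity

The function $\beta$ is always unique. It is tempting to conjecture that the whole equilibrium is unique for all private values. This is false.

**Example 2.** The value pairs $(3,3),(3,5),(4,3),(4,5)$ have probabilities $\frac2{11},\frac1{11},\frac4{11},\frac4{11}$. These values are strictly affiliated. We have $K(4,5)=22$ and $K=11$ elsewhere. Also $\mu_1(4)=\mu_2(3)=\frac2{11}$ and $\mu_1(3)=\mu_2(5)=\frac1{11}$.

The constant part of $K$ does not affect the ranking game. Hence any rankings in which the high types hold the ranks $(0,\frac1{11})$ form a saddle point. Bidder 2 bids uniformly on $[0,2]$ with value 3, and on $[2,4]$ with value 5. With value 4, bidder 1 spreads half his probability over $[2,4]$ and half over *either* $[0,1]$ *or* $[1,2]$. With value 3 he uses the other of these two intervals. The two equilibria differ in revenue by $1/11$.

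The next theorem shows that such examples are exceptional. Let $\bar v_i=\mathbb E[v_i\mid s_i]$, and call the probability measure
$$
\lambda_i(ds_j)=v_i\,\pi(ds_j\mid s_i)/\bar v_i
$$
bidder $i$'s *belief*. With private values, these are just his value and his ordinary belief.

**Theorem 3.** *Assume (1).*

*(i) If the conditional distribution of $\bar v_i$ given $\lambda_i$ is almost surely atomless, then bidder $i$'s equilibrium strategy is unique and pure.*

*(ii) Fix finite type spaces, $\pi$ and $w$. The equilibrium is unique whenever each cost vector $c_i$ avoids a certain finite union of proper linear subspaces.*

*(iii) Fix any model, and replace $c_i$ by $c_i+\varepsilon_i$. For almost every $(\varepsilon_1,\varepsilon_2)\in(0,\infty)^2$, all equilibria give the same expected bid for each bidder, and hence the same revenue.*

Part (i) uses a purification argument in the spirit of Radner and Rosenthal (1982). It applies to any model once each value is multiplied by an independent, privately observed, atomless shock, however close to 1. It also applies when a bidder has an atomless value and only countably many possible beliefs.

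### 3.2 Strength and Information

Both bidders re-optimize when the environment changes. Winning probabilities nevertheless move in the natural direction.

**Corollary 2.** *With private values and any prior, bidder 1's equilibrium probability of winning weakly increases if his value is raised type by type. It also weakly increases if it becomes common knowledge that he privately observes an additional signal.*

*Proof.* By Lemma A.1 and (5), this probability equals
$$
\sup_{b_1}\inf_{b_2}\big\{\Pr(\text{1 wins})-\mathbb E[b_1/v_1]+\mathbb E[b_2/v_2]\big\},
$$
where the supremum and infimum are over strategies of finite expected cost. The first change raises the objective. The second enlarges bidder 1's strategy set. ∎

## 4 Interdependent Values

Condition (1) cannot simply be dropped from Theorem 1, even with independent signals and almost constant values.

**Example 3.** Let $s_1,s_2\in\{-1,1\}$ be independent and uniform. Let $v_1=3(1+\delta s_1s_2)$ and $v_2=1-\delta s_1s_2$, where $0<\delta<2/5$.

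In one equilibrium both bidders ignore their signals. Bidder 1 bids uniformly on $[0,1]$. Bidder 2 does so with probability $1/3$ and otherwise bids zero.

For a second equilibrium, put $a=(1+\delta)/2$. Bidder 1's types $-1$ and $1$ bid uniformly on $[0,a]$ and $[a,1]$, with c.d.f.s $x_-$ and $x_+$. Bidder 2's type $-1$ bids zero. Her type $1$ has density $\frac2{3(1-\delta)}$ on $[0,a]$ and $\frac2{3(1+\delta)}$ on $[a,1]$, with the remaining mass at zero. On $[0,1]$, her type $1$ earns $0$, and her type $-1$ would earn $\delta(x_+-x_-)\le0$. Each type of bidder 1 has marginal gain $1$ on his own interval, more than $1$ below it, and less than $1$ above it. This is therefore an equilibrium. Bidder 1's bid distribution differs from that in the first equilibrium, and its density is increasing on $[0,1]$.

With ordered bidders, uniqueness returns. Drop (1), and define
$$
A(p,q)=(v_1f)(Q_1(p),Q_2(q)),\qquad B(p,q)=(v_2f)(Q_1(p),Q_2(q)).
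$$
Assume that these functions are bounded. Extend $A$ to $p=1$ and $B$ to $q=1$ by monotone limits.

The following recursion is a grid version of Siegel's (2014) construction from the top. Start at $(p,q)=(1,1)$ with two counters $L_1=L_2=0$.

- If $L_1\le L_2$, move left by $1/N$ and add $\int_{p-1/N}^pB(u,q)\,du$ to $L_1$.
- Otherwise, move down by $1/N$ and add $\int_{q-1/N}^qA(p,u)\,du$ to $L_2$.

Stop on reaching an axis, and call the resulting path the *$N$th staircase*.

**Theorem 4.** *Let both bidders be ordered, with $A$ and $B$ positive and bounded. An equilibrium exists. There is one function $\phi$ such that, in every equilibrium, bidder 1 wins almost surely when $p_2<\phi(p_1)$ and loses almost surely otherwise. Inside the open unit square, the staircases converge to the graph of $\phi$.*

*If $v_1f$ is continuous in $s_1$, the equilibrium is unique. With $q_0=\phi(0+)$, it is given by $b_2=0$ on $[0,q_0]$ and*
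$$
b_2(q)=\int_{q_0}^qA(\phi^{-1}(u),u)\,du\quad(q>q_0),\qquad b_1=b_2\circ\phi. \tag{8}
$$

The marginals are arbitrary, and measurability in the opponent's type suffices. Some continuity is needed for uniqueness of the bids. With independent uniform signals and $v_i=1+s_i+\mathbf 1\{s_i>s_j\}$, every common Lipschitz bid function with $b(0)=0$ and $1+s\le b'(s)\le2+s$ is an equilibrium.

## 5 Conclusion

Independence is not needed for the matching equation, for convexity, or for the integral formula for bids. Its role is to make sorting by value a dominant strategy in the ranking game. With arbitrary correlation, that game still describes all equilibria, and the map from ranks to bids is still unique.

Two limitations remain. When neither bidder is ordered, I do not have a closed form for the saddle points. Moreover, the conditions for full uniqueness are only sufficient. They do not decide, for example, every model with one-dimensional values and a strongly correlated Gaussian copula.

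## A Omitted proofs

### A.1 Proof of Theorem 1

Write $x$ and $y$ for strategies of bidders 1 and 2, and let $C_i=\mathbb E[c_ib_i]$. A best reply satisfies $c_ib_i\le\mathbb E[w\mid s_i]$, so we may restrict attention to strategies of finite cost. Define
$$
W^+=\kappa\{b_1\ge b_2\},\quad W^-=\kappa\{b_1>b_2\},\quad \Pi^\pm=W^\pm-C_1+C_2,\quad \Pi=\tfrac12(\Pi^++\Pi^-).
$$
Multiplying a type's payoff by $c_i(s_i)$ preserves its best replies. If a non-null set of types can improve, then a non-null subset can improve by using one common rational bid. Interim and ex ante optimality are therefore equivalent, and equilibria are exactly the saddle points of $\Pi$.

Adding $\varepsilon/c_i(s_i)$ to bidder $i$'s bids wins all former ties and costs $\varepsilon$. Hence
$$
\sup_x\Pi^+(x,y)=\sup_x\Pi^-(x,y),\qquad \inf_y\Pi^+(x,y)=\inf_y\Pi^-(x,y). \tag{A.1}
$$

**Lemma A.1.** *There is a number $V$ with the following property. Call $x$ optimal if $\Pi^-(x,\cdot)\ge V$, and call $y$ optimal if $\Pi^+(\cdot,y)\le V$. Then optimal strategies exist, the equilibria are exactly the pairs of optimal strategies, and ties have probability zero in equilibrium.*

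*Proof.* Identify $x$ with $\xi(s,b)=\Pr(b_1>b\mid s_1=s)$, an element of $L^\infty(\pi_1\otimes\mathrm{Leb})$. The $[0,1]$-valued functions that are nonincreasing in $b$ form a convex weak\* compact set. The cost $C_1=\iint c_1\xi\,db\,d\pi_1$ is lower semicontinuous on this set, being a supremum of continuous linear functionals. So
$$
X=\{x:C_1(x)\le\mathbb E[w]+1\}
$$
is a compact convex set of strategies. Define $Y$ in the same way. Strategies outside these sets do worse than bidding zero, so excluding them changes no supremum or infimum below.

Put $\xi=1$ for $b<0$. Then $W^+(x,y)$ is the decreasing limit, as $\varepsilon\downarrow0$, of
$$
\mathbb E\Big[w\,\varepsilon^{-1}\int_{b_2-\varepsilon}^{b_2}\xi(s_1,u)\,du\Big].
$$
This expression is weak\* continuous in $\xi$. Up to a constant, it integrates $\xi$ against the integrable function $\varepsilon^{-1}\mathbb E[w\mathbf 1\{u<b_2\le u+\varepsilon\}\mid s_1]$. Thus $\Pi^+$ is upper semicontinuous in $x$. Symmetrically, $\Pi^-$ is lower semicontinuous in $y$.

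We use the minimax theorem of Fan (1953). If $X$ is compact, Hausdorff and convex, $Y$ is convex, and a real function on $X\times Y$ is concave and upper semicontinuous in $x$ and convex in $y$, then $\max_X\inf_Y=\inf_Y\max_X$. Apply it to $\Pi^+$, and call the common value $V$. By (A.1), a maximizing $x$ is optimal. Also $V=\inf_Y\sup_X\Pi^-$, and lower semicontinuity shows that this infimum is attained. By (A.1), a minimizing $y$ is optimal.

A pair of optimal strategies satisfies $\Pi^+\le V\le\Pi^-$. It therefore has no ties and is a saddle point of $\Pi$. Conversely, at a saddle point of $\Pi$, (A.1) gives
$$
V\le\sup\Pi^+(\cdot,y)=\Pi(x,y)=\inf\Pi^-(x,\cdot)\le V,
$$
so both strategies are optimal. ∎

Let $\nu_i(E)=\mu_i\{b_i\in E\}$ for Borel sets $E\subseteq(0,\infty)$. Finite cost implies $\nu_i(b,\infty)<\infty$ for every $b>0$.

**Lemma A.2.** *There is one measure $\nu$ such that $\nu_1=\nu_2=\nu$ in every equilibrium.*

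*Proof.* Let $x$ and $y$ be optimal, and let $\psi\in C_c^\infty(0,\infty)$. For small $|\varepsilon|$, the map $\tau=\mathrm{id}+\varepsilon\psi$ is an increasing homeomorphism of $[0,\infty)$. The profiles $(\tau x,y)$ and $(x,\tau^{-1}y)$ have the same winner. The inequalities $\Pi(\tau x,y)\le V\le\Pi(x,\tau^{-1}y)$ therefore give
$$
\int(b-\tau^{-1}(b))\,d\nu_2\le\int(\tau(b)-b)\,d\nu_1,
$$
that is, $\varepsilon\int\psi\circ\tau^{-1}\,d\nu_2\le\varepsilon\int\psi\,d\nu_1$. Divide by $\varepsilon$ and let it tend to zero from each side. This gives $\int\psi\,d\nu_1=\int\psi\,d\nu_2$. Since any optimal $x$ can be paired with any optimal $y$, the measure is common to all equilibria. ∎

**Lemma A.3.** *In any equilibrium, for $I=(a,a')$ with $0<a<a'$, and for $i\ne j$,*
$$
\int_I(b-a)\,d\nu\ \le\ \kappa\{b_1,b_2\in I,\ b_j>b_i\}\ \le\ \int_I(a'-b)\,d\nu. \tag{A.2}
$$
*Moreover, $\nu$ has a nonincreasing density.*

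*Proof.* If bidder $i$ raises all bids in $I$ to $a'$, he gains at least the middle term and pays the right-hand term. This proves the second inequality.

Now let bidder $j$ lower each bid $b\in I$ to $\min\{b,a+\delta\}$. Ties were null, so she loses at most the middle term. She saves $\int_I(b-a-\delta)^+d\nu$. Letting $\delta\downarrow0$ proves the first inequality.

It follows that $\int_I\big(b-\frac{a+a'}2\big)\,d\nu\le0$ for every such interval. Mollifications of $\nu$ inherit this inequality away from zero. For a smooth density $g$, the integral equals $g'\big(\frac{a+a'}2\big)|I|^3/12+o(|I|^3)$, so $g'\le0$. The distributional derivative of $\nu$ is thus nonpositive, which proves the last assertion. ∎

Put $H(b)=\nu(b,\infty)$ and $\beta(r)=\inf\{b\ge0:H(b)\le r\}$, with $\beta(\infty)=0$. The function $H$ is convex, and it is strictly decreasing where it is positive. So $\beta$ is convex, is strictly decreasing on $(0,m^*)$, and vanishes from $m^*$ on, where $m^*=H(0)\le\min\{m_1,m_2\}$. Each bidder's equilibrium cost is $C^*=\int H=\int\beta$. Hence $V=\kappa\{\text{1 wins}\}$.

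**Lemma A.4.** *Every finite-cost strategy of bidder $i$ has the form $\gamma(\sigma_i)$ for some ranking $\sigma_i$. Here $\gamma$ is the generalized inverse of $H_i(b)=\mu_i\{b_i>b\}$, defined as $\beta$ was. Its cost is $\int_0^\infty\gamma$.*

*Proof.* Give a positive bid $b$ the rank $H_i(b)+U\,[H_i(b-)-H_i(b)]$, where $U$ is an independent uniform variable. Under $\mu_i$, these ranks have Lebesgue distribution on $(0,H_i(0))$, and $\gamma(\sigma_i)=b_i$ almost surely.

If $H_i(0)=\infty$, give zero bids the rank $\infty$. Otherwise, partition the types into countably many sets of finite $\mu_i$-measure. Spread the zero bids of these sets uniformly over consecutive intervals of the corresponding lengths, starting at $H_i(0)$. Then (2) holds. Finally, $C_i=\int H_i=\int\gamma$. ∎

*Equilibria give saddle points.* By Lemma A.4, an equilibrium has the form $x=\beta(\sigma_1)$, $y=\beta(\sigma_2)$. Take any such representation. For any ranking $\sigma_1'$, the strategy $\beta(\sigma_1')$ costs $C^*$. Since $\beta$ is nonincreasing and $y$ is optimal,
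$$
R(\sigma_1',\sigma_2)\le W^+(\beta(\sigma_1'),y)\le V.
$$
Symmetrically, $R(\sigma_1,\sigma_2')\ge V$ for every ranking $\sigma_2'$. So $(\sigma_1,\sigma_2)$ is a saddle point, and the ranking game has value $V$.

*Saddle points give equilibria.* Let $\sigma_1$ satisfy $R(\sigma_1,\cdot)\ge V$. We show that $x=\beta(\sigma_1)$ is optimal. The argument for bidder 2 is symmetric.

Fix an optimal $y$ and any finite-cost strategy $y'$. Put $\Delta=C_2(y')-C^*$ and $y_\varepsilon=(1-\varepsilon)y+\varepsilon y'$. By Lemma A.4, $y_\varepsilon=\gamma_\varepsilon(\sigma_2^\varepsilon)$ for some ranking $\sigma_2^\varepsilon$. Let bidder 1 use the same map from ranks to bids, $x_\varepsilon=\gamma_\varepsilon(\sigma_1)$. Then
$$
C_1(x_\varepsilon)\le\int_0^\infty\gamma_\varepsilon=C^*+\varepsilon\Delta.
$$
Optimality of $y$ gives $W^+(x_\varepsilon,y)\le V+\varepsilon\Delta$. Therefore
$$
V\le R(\sigma_1,\sigma_2^\varepsilon)\le W^+(x_\varepsilon,y_\varepsilon)\le(1-\varepsilon)(V+\varepsilon\Delta)+\varepsilon W^+(x_\varepsilon,y').
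$$
Rearranging,
$$
W^+(x_\varepsilon,y')\ge V-(1-\varepsilon)\Delta.
$$
As $\varepsilon\downarrow0$, the cost-weighted tails of $y_\varepsilon$ converge to $H$. Since $\beta$ is continuous, $\gamma_\varepsilon\to\beta$ on $(0,\infty]$. The event $\{b_1\ge b_2\}$ is closed, so the reverse Fatou lemma yields $W^+(x,y')\ge V-\Delta$. Because $C_1(x)=C^*$, this says that $\Pi^+(x,y')\ge V$. As $y'$ was arbitrary, (A.1) shows that $x$ is optimal.

*The formula for $\beta$.* Take any saddle point and its equilibrium. For $r+\varepsilon<m^*$, apply (A.2) to $I=(\beta(r+\varepsilon),\beta(r))$ and add the two cases of $(i,j)$:
$$
2\int_r^{r+\varepsilon}[\beta(u)-\beta(r+\varepsilon)]\,du\le\kappa\{\sigma_1,\sigma_2\in(r,r+\varepsilon)\}\le2\int_r^{r+\varepsilon}[\beta(r)-\beta(u)]\,du.
$$
Both bounds equal $-\beta'(r+)\varepsilon^2+o(\varepsilon^2)$. For $r\ge m^*$, the event in the middle is a tie at zero and is null. Thus $k(r)=-\beta'(r+)$ for every $r>0$. Since $\beta$ is convex and tends to zero, (i) and (ii) follow. Part (iii) follows from Lemmas A.1–A.3. ∎

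### A.2 Proof of Theorem 2

For almost every $s_1$, we have $\int K(s_1,\cdot)\,d\mu_2=\bar v_1(s_1)<\infty$. Since $K$ is positive and increasing in $s_2$, it follows that $S_2(p)<\infty$ for $p>0$. The sorted ranking is therefore well defined.

*(i)* Against type $s_1$ at a finite rank $r$, bidder 2 wins the weight
$$
\int K(s_1,t)\,g_r(t)\,\mu_2(dt),\qquad g_r(t)=\Pr(\sigma_2<r\mid s_2=t).
$$
The function $g_r$ lies in $[0,1]$ and has $\mu_2$-integral $\min\{r,m_2\}$. As $K$ is strictly increasing in $t$, the weight is uniquely maximized by putting this mass on the highest types. The sorted ranking does so for every $r$. It also always beats the rank $\infty$. It is therefore dominant.

In a saddle point, $g_r$ must agree with its sorted counterpart for almost every $r<m_1$, and hence for all such $r$ by continuity. Since $\beta$ vanishes from $m_1$ on, bidder 2's bid distribution is that of $\beta(S_2(p_2))$ for almost every type. Bidder 1's saddle-point rankings are exactly his best replies to the dominant ranking. These are the solutions of (6).

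*(ii)* Apply (i) to both bidders. For $r+\varepsilon<m$, the ratio in (3) is the average of $K(\theta_1(u),\theta_2(u'))$ over $(r,r+\varepsilon)^2$. By monotonicity, it lies between the values of $K(\theta_1(\cdot),\theta_2(\cdot))$ at $r+\varepsilon$ and at $r$. Thus $k(r)=K(\theta_1(r),\theta_2(r))$ for all but countably many $r<m$. Also $k=0$ from $m$ on. This gives (7).

*(iii)* The argument is the subtwist argument of Chiappori, McCann and Nesheim (2010). Against bidder 2's unique strategy, type $s$ of bidder 1 maximizes $\Gamma(s,r)-\beta(r)$ over $r\in[0,m^*]$.

Take $r_0\in(0,m^*)$ at which $\beta$ is differentiable and $\theta_2$ is continuous. Only countably many points are excluded. Suppose that $r_0$ is a best reply for two types $s\ne s'$. Their first-order conditions give
$$
K(s,\theta_2(r_0))=K(s',\theta_2(r_0)).
$$
Since $\pi_2$ is atomless, $\theta_2$ is strictly decreasing. The ratio assumption then shows that, after exchanging $s$ and $s'$ if necessary, $D=\Gamma(s',\cdot)-\Gamma(s,\cdot)$ has a strict global minimum at $r_0$. For $r\ne r_0$,
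$$
\Gamma(s,r)-\beta(r)=\Gamma(s',r)-\beta(r)-D(r)<\Gamma(s',r_0)-\beta(r_0)-D(r_0)=\Gamma(s,r_0)-\beta(r_0).
$$
So $s$ has only one best reply. Hence almost every rank in $(0,m^*)$ is a best reply for at most one type that has several best replies.

Types with a single best reply behave identically in all equilibria. By (2), the rank measure on $(0,m^*)$ left for the other types is then also the same in all equilibria. Almost every such rank can be held by only one of those types. The joint distribution of types and positive bids is therefore determined, and so is the strategy. ∎

### A.3 Proof of Theorem 3

*(i)* Take $i=1$ and fix an optimal $y$. For a belief $\lambda$, let $g_\lambda(b)$ be the probability of $\{b_2\le b\}$ under $\lambda$ and $y$. Define
$$
u(\lambda,v)=\sup_{b\ge0}\{vg_\lambda(b)-b\}.
$$
The supremum can be taken over rational bids, so $u$ is Borel. It is convex in $v$.

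Every optimal $x$ maximizes $\Pi^+(\cdot,y)$, so almost every type uses only maximizers of this problem. A maximizer $b$ gives the subgradient $g_\lambda(b)$ of $u(\lambda,\cdot)$, and distinct maximizers give distinct subgradients. Types with several maximizers thus lie in the Borel set where $u(\lambda,\cdot)$ is not differentiable. For each $\lambda$, this set contains only countably many $v$. It is null by the hypothesis, so $x$ is unique and pure.

*(ii)* Discard types of probability zero. Regard $\kappa$ as a matrix and $\mu_i$ as a vector. For each pair of sets $I\subseteq\Theta_1$ and $J\subseteq\Theta_2$, impose two requirements:

- the subvector $\mu_{1,I}$ lies in the column space of $\kappa_{IJ}$ only if $\operatorname{rank}\kappa_{IJ}=|I|$;
- the subvector $\mu_{2,J}$ lies in the row space of $\kappa_{IJ}$ only if $\operatorname{rank}\kappa_{IJ}=|J|$.

These exclude finitely many proper subspaces of cost vectors.

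Let $(x,y)$ and $(\tilde x,\tilde y)$ be equilibria, written as vectors of bid c.d.f.s. By Lemma A.3, they are absolutely continuous on $(0,\infty)$. At almost every $b>0$, let $I$ and $J$ be the sets of types that have positive density at $b$ in at least one of the two equilibria. By interchangeability, $b$ is a best reply for these types against both opposing strategies. The first-order conditions are
$$
\kappa_{IJ}\,y_J'=\kappa_{IJ}\,\tilde y_J'=\mu_{1,I},\qquad \kappa_{IJ}^{\top}x_I'=\kappa_{IJ}^{\top}\tilde x_I'=\mu_{2,J}.
$$
So either both sets are empty, or $\kappa_{IJ}$ is square and nonsingular. In both cases the densities agree. All the c.d.f.s tend to 1, so the equilibria coincide.

*(iii)* Let $V(\varepsilon_1,\varepsilon_2)$ be the value in Lemma A.1. For fixed $\varepsilon_2$, it is a supremum over $x$ of affine functions of $\varepsilon_1$, with slopes $-\mathbb E[b_1]$. It is therefore convex in $\varepsilon_1$, and every optimal $x$ supplies a subgradient. Thus $\mathbb E[b_1]$ is unique for all but countably many $\varepsilon_1$. Symmetrically, $V$ is concave in $\varepsilon_2$, and $\mathbb E[b_2]$ is unique wherever that partial derivative exists. Fubini's theorem completes the proof. ∎

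### A.4 Proof of Theorem 4

Let $M$ bound $A$ and $B$. Call $(G_1,G_2)$ *admissible* if both functions are continuous and strictly increasing on some interval $[0,\bar b]$, with values in $[0,1]$, if $G_i(\bar b)=1$ and $G_1(0)G_2(0)=0$, and if for $0<b<b'<\bar b$,
$$
\begin{aligned}
\int_{G_2(b)}^{G_2(b')}A(G_1(b),q)\,dq&\le b'-b\le\int_{G_2(b)}^{G_2(b')}A(G_1(b'),q)\,dq,\\
\int_{G_1(b)}^{G_1(b')}B(p,G_2(b))\,dp&\le b'-b\le\int_{G_1(b)}^{G_1(b')}B(p,G_2(b'))\,dp.
\end{aligned}\tag{A.3}
$$

*Step 1: equilibria are exactly the profiles $b_i=G_i^{-1}(p_i)$ with $(G_1,G_2)$ admissible.*

The gain from raising a bid is either negative for all types or strictly increasing in the bidder's type. Equilibrium bids are therefore monotone in type, and they can be written as $G_i^{-1}(p_i)$, where $G_i$ is the bid c.d.f. They are at most $M$.

Since $A$ and $B$ are positive, the bidders cannot both have an atom at the same bid. Suppose that $G_1$ has an atom at $b>0$. That bid must sometimes win, so $G_2(b-)>0$. Bidder 2's types who bid just below $b$ then have quantiles bounded away from zero. By monotonicity of $B$, their gain from beating the atom is bounded away from zero too. So bidder 2 places no bids just below $b$, and bidder 1 gains by lowering his bid, a contradiction. The same argument applies to $G_2$.

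If one c.d.f. is constant on an open interval, the other bidder does not bid there. A common gap below the top is impossible, because types bidding just above it would gain by moving to near its lower end. This proves everything except (A.3).

Those inequalities say that the quantiles bidding $b$ and $b'$ do not want to imitate each other. They hold for almost all quantiles. Approaching $b$ from above and $b'$ from below extends them to all pairs, by monotonicity of $A$ and $B$.

Conversely, (A.3) rules out deviations by the types who bid in $(0,\bar b)$. By monotonicity, it also rules out deviations by those who bid zero.

*Step 2: the matching is unique.*

For an equilibrium, let $\phi=G_2\circ b_1$. This function is continuous, is strictly increasing where it is positive, and satisfies $\phi(1)=1$. It determines the winner as stated.

Suppose that another equilibrium has $\tilde\phi(p)>\phi(p)$ for some $p$. By increasing $p$ if necessary, we may assume $\phi(p)>0$. Let $p^*>p$ be the first point at which the two functions agree, and let $q^*$ be their value there. Put
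$$
\ell=b_1(p^*)-b_1(p),\qquad \tilde\ell=\tilde b_1(p^*)-\tilde b_1(p).
$$
On a sufficiently short interval $[u,u']\subset[p,p^*)$, we have $\phi(u')\le\tilde\phi(u)$. Then (A.3) gives
$$
b_1(u')-b_1(u)\le\int_u^{u'}B(z,\phi(u'))\,dz\le\int_u^{u'}B(z,\tilde\phi(u))\,dz\le\tilde b_1(u')-\tilde b_1(u).
$$
Summing and using continuity, we obtain $\ell\le\tilde\ell$.

On $[\tilde\phi(p),q^*)$ we have $\tilde\phi^{-1}<\phi^{-1}$. The same argument with $A$ shows that the increments of $\tilde b_2$ there are at most those of $b_2$. Hence
$$
\tilde\ell=\tilde b_2(q^*)-\tilde b_2(\tilde\phi(p))\le b_2(q^*)-b_2(\tilde\phi(p))<b_2(q^*)-b_2(\phi(p))=\ell,
$$
a contradiction.

*Step 3: existence and convergence.*

Parametrize each staircase by its length $u$, and let the counters accumulate continuously along each step. Hold everything constant after the staircase stops. The coordinates and counters are uniformly Lipschitz, and induction gives $|L_1-L_2|\le M/N$. Every subsequence therefore has a further subsequence converging uniformly to a path $(p(u),q(u))$ with a common counter $L(u)$.

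Let $\bar u$ be the first time this path reaches an axis. Take $u<u'<\bar u$. For $0<p^-<p(u')$, and for $p^+\in(p(u),1]$ or $p^+=1$, passing to the limit gives
$$
\int_{q(u')}^{q(u)}A(p^-,z)\,dz\le L(u')-L(u)\le\int_{q(u')}^{q(u)}A(p^+,z)\,dz.
$$
The analogous inequalities hold for $B$. By positivity, if one of $p,q,L$ is constant on an interval, then all three are. Since $p+q=2-u$, all three are strictly monotone on $[0,\bar u]$.

Define
$$
G_1(L(\bar u)-L(u))=p(u),\qquad G_2(L(\bar u)-L(u))=q(u).
$$
Apply the displayed inequalities to slightly smaller intervals, with $p^-=p(u')$ and $p^+=p(u)$, and then let those intervals increase to $[u,u']$. Together with the inequalities for $B$, this gives (A.3). So an equilibrium exists. By Step 2, all subsequential limits trace the same curve in the open square.

*Step 4: the bids.*

Suppose that $v_1f$ is continuous in $s_1$. Then $A(\cdot,u)$ can jump only at the countably many discontinuities of $Q_1$. As $\phi^{-1}$ is strictly increasing, $A(\cdot,u)$ is continuous at $\phi^{-1}(u)$ for all but countably many $u$. Sum the first line of (A.3) over finer and finer partitions of a compact subinterval of $(q_0,1)$. By bounded convergence, both bounds tend to the integral of $A(\phi^{-1}(u),u)$ over that subinterval. Since $b_2(q_0)=0$, this proves (8). Together with Step 2, it proves uniqueness. ∎
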